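\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newenvironment{stm}[1]{\par\medskip\noindent\textbf{#1.} \itshape}{\par\medskip}
\newenvironment{prf}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\Large Global exact controllability of the}\\[3pt]
{\Large Navier--Stokes--Cahn--Hilliard system}\\[3pt]
{\Large by a localized chemical source}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

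\bigskip
\noindent Abstract. We study phase separation in a viscous incompressible binary fluid, with the logarithmic potential and no-slip walls, in a bounded domain of dimension two or three. The only control is a scalar source of zero mean in the Cahn--Hilliard equation, supported in an arbitrary open set. No force is applied to the fluid. We prove that, in any positive time, every state of finite energy can be steered exactly to every trajectory of the same mass, and in particular to every stationary state. We also prove that such a source can make the velocity of every weak solution follow any prescribed continuous solenoidal path in the whole domain, with arbitrary accuracy. Both results come from the quadratic capillary stress. The linearized system is in general not controllable.

\section{Introduction}

We deal with the Cahn--Hilliard equation coupled with the incompressible Navier--Stokes equations, known as model H (see \cite{HH}, \cite{Abels}):
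\begin{align}
&v_t+\dv(v\otimes v)-\nu\Delta v+\nabla p=-\dv(\nabla\ph\otimes\nabla\ph),\quad \dv v=0, &&\text{in }(0,T)\times\Omega,\label{ns}\\
&\ph_t+v\cdot\nabla\ph-\Delta\mu=f,\quad \mu=-\Delta\ph+F'(\ph), &&\text{in }(0,T)\times\Omega,\label{ch}\\
&v=0,\quad \partial_n\ph=\partial_n\mu=0, &&\text{on }(0,T)\times\Gamma,\label{bc}\\
&v(0)=v_0,\quad \ph(0)=\ph_0, &&\text{in }\Omega.\label{ic}
\end{align}
Here $\Omega\subset\mathbb R^d$, $d=2,3$, is a bounded connected open set with smooth boundary $\Gamma$ and outer normal $n$. The unknowns are the velocity $v$, the pressure $p$, the order parameter $\ph$ and the chemical potential $\mu$. The viscosity $\nu>0$ is arbitrary, and the density, mobility and capillarity coefficient have been scaled to one. The potential is the Flory--Huggins one,
\[
F(r)=\frac\theta2\big[(1+r)\log(1+r)+(1-r)\log(1-r)\big]-\frac{\theta_0}2r^2,\qquad |r|\le1,\quad 0<\theta<\theta_0 .
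\]
We fix a nonempty open set $\omega\subset\Omega$. A \emph{control} is a function
\[
f\in L^\infty((0,T)\times\Omega),\qquad f=0\text{ outside }\omega,\qquad \int_\Omega f(t)\,dx=0\ \text{ for a.e. }t .
\]
Thus a control only redistributes the two components inside $\omega$.

Barbu, Colli, Gilardi and Marinoschi \cite{BCGM} stabilized the Cahn--Hilliard equation, with quartic potential and coupled with a heat equation, by one localized controller in each equation. Their initial datum has to be close to the stationary state, and the gradient and Laplacian of that state have to be small. Behind their theorem lies the question of how far a localized action can direct phase separation: from arbitrary data, toward arbitrary states, and when the order parameter is coupled with a field on which one cannot act. We answer this question for the hydrodynamic coupling.

For the Cahn--Hilliard equation without flow, approximate controllability with sublinear nonlinearities is proved in \cite{DR}, local exact controllability in one dimension in \cite{Guz}, and stabilization to trajectories of a nonisothermal model in \cite{AFR}. Global controllability on the torus is obtained in \cite{HMT} with the help of Fourier modes acting everywhere, and the replacement of these modes by localized profiles is left open there.

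Two works are closest to ours. In \cite{HMW}, model H with quartic potential is shown to be approximately controllable on $\mathbb T^3$ by Fourier modes acting in both equations. In \cite{BDMM}, a one-dimensional analogue is controlled locally, around certain steady states, by a localized source in the phase equation. The case $d\ge2$ is listed there as open, already at the level of the Carleman estimate with the boundary conditions \eqref{bc}.

For a single fluid, small-time global controllability is proved in \cite{CMS} under Navier conditions, and the no-slip case is treated in the recent preprints \cite{NS1}, \cite{NS2}, \cite{HLZZ}. These results use a force or a boundary velocity. Neither is available here, and we do not rely on them.

\subsection{Main results}

\subparagraph{Functional framework.}
Let $H=L^2(\Omega)$ and $V=H^1(\Omega)$. Let $H_\sigma$ and $V_\sigma$ be the closures in $L^2$ and $H^1$ of the solenoidal fields of class $C_c^\infty(\Omega)$, and let $\PP$ be the Leray projection. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. We fix the mean value $m\in(-1,1)$ and set
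\[
\Phi=\Big\{\ph\in V:\ |\ph|\le1,\ \int_\Omega\ph=m|\Omega|\Big\},\qquad
E(\ph)=\int_\Omega\Big(\frac12|\nabla\ph|^2+F(\ph)\Big).
\]
The capillary force is $G(\ph)=-\PP\dv(\nabla\ph\otimes\nabla\ph)=-\PP(\ph\nabla\mu)$.

Given $v\in L^\infty(0,T;H_\sigma)\cap L^2(0,T;V_\sigma)$, $\ph_0\in\Phi$ and a control $f$, equation \eqref{ch} with its boundary and initial conditions has a unique solution
\[
\ph\in C([0,T];\Phi)\cap H^1(0,T;V')\cap L^2(0,T;H^2(\Omega)),\qquad \mu\in L^2(0,T;V),
\]
and
\begin{equation}\label{chen}
\frac d{dt}E(\ph)+\|\nabla\mu\|^2=(\ph v,\nabla\mu)+(f,\mu).
\end{equation}
Such a pair $(v,\ph)$ is a \emph{weak solution} if, in addition, $v$ is weakly continuous in $H_\sigma$, $v(0)=v_0$, \eqref{ns} holds in the sense of distributions, and
\begin{equation}\label{kin}
\frac12\|v(t)\|^2+\nu\int_{t'}^t\|\nabla v\|^2\le\frac12\|v(t')\|^2+\int_{t'}^t(G(\ph),v)
\end{equation}
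for $t'=0$ and a.e.\ $t'>0$, and all $t\ge t'$. By \eqref{chen}, this is the usual inequality for the total energy.

Weak solutions exist for all data in $H_\sigma\times\Phi$, and they are unique if $d=2$. These facts are proved in \cite{Abels} and \cite{GMT} for $f=0$. The same proofs apply with a control, which preserves the mean, satisfies $|(f,\mu)|\le C\|\nabla\mu\|$, and cancels in the difference of two solutions.

\begin{stm}{Theorem 1.1}
Let $T>0$ and $(v_0,\ph_0)\in H_\sigma\times\Phi$. Let $(\bar v,\bar\ph)$ be any weak solution on $[0,T]$ of the uncontrolled system with data in $H_\sigma\times\Phi$. Then there are a control $f$ and a weak solution of \eqref{ns}--\eqref{ic} such that
\[
v(T)=\bar v(T),\qquad \ph(T)=\bar\ph(T).
\]
\end{stm}

For $d=3$ uniqueness is not known, and the theorem provides one controlled weak solution, as in \cite{CMS}. The next result concerns all weak solutions.

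\begin{stm}{Theorem 1.2}
Let $T,\eps>0$, $v^*\in C([0,T];H_\sigma)$ and $\ph_1\in\Phi$. There is a control $f$, piecewise constant in time with values in $C_c^\infty(\omega)$, such that every weak solution with $v_0=v^*(0)$ and arbitrary $\ph_0\in\Phi$ satisfies
\[
\sup_{0\le t\le T}\|v(t)-v^*(t)\|<\eps,\qquad \|\ph(T)-\ph_1\|_V<\eps .
\]
\end{stm}

Nothing similar holds for a single fluid driven by a force in $\omega$, because a uniform $L^2$ limit of its velocities still solves the Navier--Stokes equations outside $\overline\omega$.

Theorem 1.1 and its local version, Theorem 3.1, give the following finite-time form of stabilization, with no restriction on the stationary state.

\begin{stm}{Corollary 1.3}
Let $(0,\ph_\infty)$, $\ph_\infty\in\Phi$, be a stationary solution and let $T>0$. Every state in $H_\sigma\times\Phi$ can be steered to $(0,\ph_\infty)$ in time $T$. If $v_0\in V_\sigma$, $\partial_n\ph_0=0$, and the initial distance $\eps$ from $(0,\ph_\infty)$ in $H^1\times H^2$ is small, this can be done with $|f|\le\eps^{1/4}$ and with a strong solution that stays within distance $\eps^{1/4}$.
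\end{stm}

The global statements use the bound $|\ph|\le1$, so they do not cover polynomial potentials, and they give no estimate of the size of $f$. The local result holds for any smooth potential.

\subsection{Preliminaries and plan of the paper}

Around $(0,m)$ the linearized velocity solves the free Stokes system. Hence even the local problem cannot be solved by linearization. We proceed as follows.

(i) We control the linearized system by a source and by an auxiliary symmetric stress, both supported in $\omega$ (Section 2). A stress exerts no net force or torque, so the adjoint velocity is observed only modulo rigid motions. The spatial weights are those of \cite{FI}, and the pressure is treated in the spirit of \cite{FGIP}.

(ii) We produce the auxiliary stress, up to a smaller error, by fast oscillations of $\ph$ inside $\omega$, and iterate (Section 3). The decomposition of the stress is Nash's \cite{Nash}, as used for fluids in \cite{DS}. The sequence of shrinking intervals recalls \cite{LR}. Quadratic terms generate missing control directions in \cite{AS}, \cite{CL} and \cite{HLZZ}. A quantitative approximate construction is also combined with small-time linear control costs in \cite{NS2}.

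(iii) We show that a short strong pulse in $\omega$ resets $\ph$ to any profile in the whole of $\Omega$, while giving the fluid almost no impulse (Section 4.1). This rests on a Hele-Shaw type limit and on the duality proof of Runge's theorem \cite{Lax}.

(iv) Frequent resets hold $\ph$ near a pattern whose capillary force is any prescribed force. This gives Theorem 1.2 and then Theorem 1.1 (Section 4.2).

\subparagraph{Notation.}
The letter $C$ denotes constants that may change from line to line, and $e(u)$ is the symmetric gradient of $u$. The inverse of $-\Delta$ with Neumann conditions, on elements of zero mean, is $N$, and $\|y\|_*=\|\nabla Ny\|$. We put
\[
\Phi_r=\{\psi\in\Phi\cap C^\infty(\overline\Omega):\ \max|\psi|<1,\ \partial_n\psi=0\}.
\]
The Neumann heat flow shows that $\Phi_r$ is dense in $\Phi$. Forces are measured in the sum space $\cF=L^1(0,T;H_\sigma)+L^2(0,T;V_\sigma')$. A solution is \emph{regular} on a compact interval $I$ if it is smooth on $I\times\overline\Omega$ and $|\ph|<1$ there.

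\subparagraph{Tools.}
For solutions of \eqref{ch} we have, at a.e.\ time, the standard inequalities (see \cite{Abels}, \cite{GMT})
\begin{equation}\label{t1}
(\nabla\mu,\nabla\ph)\ge\|\Delta\ph\|^2-\theta_0\|\nabla\ph\|^2,\qquad \|\mu\|_V\le C(1+\|\nabla\mu\|).
\end{equation}
We also use the inequalities of Gagliardo--Nirenberg and Agmon,
\begin{equation}\label{t2}
\|\nabla y\|_{L^4}^2\le C\|y\|_\infty\|y\|_{H^2},\qquad \|y\|_\infty^2\le C\|y\|_V\|y\|_{H^2}.
\end{equation}
Since $|\ph|\le1$ gives $\|\nabla\ph\|^2\le C\|\Delta\ph\|$, it follows that
\begin{equation}\label{t3}
\|\ph\|_{H^2}^3\le C(1+\|\nabla\mu\|^2),\qquad \|G(\ph)\|\le\|\nabla\mu\|,\qquad \|G(\ph)\|_{V_\sigma'}\le C\|\ph\|_{H^2}.
\end{equation}
Finally, take finitely many amplitudes $a_j$ with compact support in $\Omega$, and vectors $k_j\ne0$ with $k_i\ne\pm k_j$ for $i\ne j$. We set
\begin{equation}\label{Y}
Y_\lambda=-\lambda^{-2}\sum_j|k_j|^{-2}\dv\big(a_jk_j\cos(\lambda k_j\cdot x)\big).
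\end{equation}
Then $Y_\lambda$ has zero mean, $Y_\lambda=O(\lambda^{-1})$, and $\nabla Y_\lambda=\sum_ja_jk_j\cos(\lambda k_j\cdot x)+O(\lambda^{-1})$. The non-oscillating part of $\nabla Y_\lambda\otimes\nabla Y_\lambda$ is therefore $\frac12\sum_ja_j^2k_j\otimes k_j+O(\lambda^{-1})$.

\section{Controllability of the linear system}

In Sections 2 and 3, $(\bar v,\bar\ph)$ is an uncontrolled solution that is regular on an interval $I_0$ of length at most $1$, and $b=F''(\bar\ph)$. Note that $\partial_nb=0$. Constants may depend on this solution, but not on the subinterval of $I_0$ under consideration.

For $U=(z,y)=(v-\bar v,\ph-\bar\ph)$ the system reads
\begin{equation}\label{dev}
\cL U+Q(U)=(0,f),\qquad z=0,\quad \partial_ny=\partial_n\Delta y=0\ \text{ on }\Gamma,
\end{equation}
where, with $\cL_0z=z_t+\PP\big(-\nu\Delta z+\dv(\bar v\otimes z+z\otimes\bar v)\big)$,
\begin{align*}
\cL U&=\begin{pmatrix}\cL_0z+\PP\dv(\nabla\bar\ph\otimes\nabla y+\nabla y\otimes\nabla\bar\ph)\\
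y_t+\Delta^2y-\Delta(by)+\bar v\cdot\nabla y+z\cdot\nabla\bar\ph\end{pmatrix},\\
Q(U)&=\begin{pmatrix}\PP\dv(z\otimes z+\nabla y\otimes\nabla y)\\
z\cdot\nabla y-\Delta\big(F'(\bar\ph+y)-F'(\bar\ph)-by\big)\end{pmatrix}.
\end{align*}
Put $\cH=H_\sigma\times H$ and $\cV=V_\sigma\times\{y\in H^2(\Omega):\partial_ny=0\}$. Let $\cV_0$ be the subspace of $\cV$ where $y$ has zero mean. For $I=[t_0,t_0+\tau]\subset I_0$, let $\cY(I)$ be the space of
\[
U\in H^1(I;\cH)\cap C(I;\cV)\cap L^2(I;H^2\times H^4)\quad\text{with }\partial_n\Delta y=0,
\]
normed by the sum of the three norms.

Apart from $\partial_t$, the Stokes operator and $\Delta^2$, all terms of $\cL$ are bounded from $\cV$ to $\cH$. By maximal regularity the linear Cauchy problem is well posed in $\cY(I)$, and
\begin{equation}\label{mr}
\|U\|_{\cY(I)}\le C\big(\|U(t_0)\|_\cV+\|\cL U\|_{L^2(I;\cH)}\big).
\end{equation}

\subsection{Observation of the adjoint system}

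After reversing time and moving $I$ to $[0,\tau]$, the adjoint system for $\Theta=(u,r)$ is
\begin{align}
&u_t-\nu\Delta u+\nabla\pi=2e(u)\bar v-r\nabla\bar\ph,\qquad \dv u=0,\label{a1}\\
&r_t+\Delta^2r=b\Delta r+\bar v\cdot\nabla r-2\dv(e(u)\nabla\bar\ph),\label{a2}\\
&u=0,\quad \partial_nr=0,\quad \partial_n\Delta r+2n\cdot e(u)\nabla\bar\ph=0\quad\text{on }\Gamma.\label{a3}
\end{align}
Its weak form is $(\Theta_t,U)+a(t;\Theta,U)=0$ for all $U=(z,y)\in\cV$, where
\begin{align*}
a(t;\Theta,U)={}&\nu(\nabla u,\nabla z)+(\Delta r,\Delta y)-(2e(u)\bar v-r\nabla\bar\ph,z)\\
&-(b\Delta r+\bar v\cdot\nabla r,y)-2(e(u)\nabla\bar\ph,\nabla y).
\end{align*}
This form is bounded on $\cV$, smooth in $t$, and coercive modulo the norm of $\cH$. Energy estimates for the time derivatives, followed by elliptic regularity, show that solutions are smooth for $t>0$ and that
\begin{equation}\label{sm}
\|\Theta(t)\|\le C\|\Theta(t')\|\quad(t'\le t),\qquad
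\|\Theta\|_{H^k((\tau/8,\tau)\times\Omega)}\le C_k\tau^{-C_k}\|\Theta(0)\|.
\end{equation}
Every pair $(0,c)$ with $c$ constant is a solution.

Fix a ball $B$ with $\overline B\subset\omega$. Let $\chi(t,x)=\chi_1(t/\tau)\chi_2(x)$, where $\chi_1\in C_c^\infty(\frac18,\frac78)$ equals $1$ on $[\frac14,\frac34]$ and $\chi_2\in C_c^\infty(\omega)$ equals $1$ on $B$. The observed quantity is $\mathcal O=(e(u),\nabla r)$.

\begin{stm}{Proposition 2.1}
For every $M\in\mathbb N$ there is $C$ such that, for $s\ge C\tau^{-5}$, every solution of \eqref{a1}--\eqref{a3} with $\Theta(0)\in\cH$ satisfies
\[
\min_{c\in\mathbb R}\|\Theta(\tau)-(0,c)\|\le e^{Cs}\|\chi\mathcal O\|_{H^{-M}(\mathbb R^{1+d})}+e^{-s}\|\Theta(0)\|.
\]
\end{stm}

\begin{prf}
Let $\beta$ be the weight of Lemma A1, so that $\beta\ge0$ and $\beta=0$ on $\Gamma$. Put $L=\max\beta+3$, $\Lambda=s/\tau$ and $J=(\tau/4,3\tau/4)$. Choose $g_0\in C_c^\infty(\frac14,\frac34)$ with $0\le g_0\le1$ and $g_0=1$ on $[\frac13,\frac23]$. Choose a smooth $g_1\ge0$ that equals $1$ outside $[\frac13,\frac23]$ and $0$ on $[\frac25,\frac35]$. Then
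\begin{equation}\label{g}
g(t)=g_0(t/\tau)e^{-Lsg_1(t/\tau)}\quad\text{satisfies}\quad |g'|\le C\Lambda\big(g+e^{-Ls}1_J\big).
\end{equation}
In this proof, the norm of an expression containing $g$ includes an $L^2$ integration in time. We write $|\cdot|_s=\|e^{s\beta}\cdot\|$, and $\|\cdot\|_\Gamma$ for the $L^2$ norm on $\Gamma$. The notation $X\lesssim X'$ means
\[
X\le CX'+C\Lambda^C\big(e^{Cs}\|\mathcal O\|_{H^4(J\times B)}+e^{-3s}\|\Theta(0)\|\big).
\]
By \eqref{sm}, every term produced by the last summand in \eqref{g} is $\lesssim0$.

\subparagraph{Step 1. The local terms.}
Let $\varrho=\xi(t)+R(t)x$, with $R$ skew, be the $L^2(B)$ projection of $u(t)$ on the rigid motions. Set $w=u-\varrho$ in all of $\Omega$. By Korn's inequality, $\|\mathcal O\|_{H^4(J\times B)}$ bounds $w$ in $L^2(J;H^3(B))$ and $w_t$ in $L^2(J;H^1(B))$.

By \eqref{a2}, the same norm bounds $r_t$ in $L^2(J\times B)$. We subtract from $r$ its mean over $J\times B$. This gives another solution, and by \eqref{sm} it increases $\|\Theta(0)\|$ at most by a constant factor. Poincar\'e's inequality then bounds $r$ in $L^2(J\times B)$ as well.

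Since $e(u)=e(w)$, equation \eqref{a1} becomes
\begin{equation}\label{weq}
w_t-\nu\Delta w+\nabla\Pi=F_1-R'x,\qquad F_1=(\bar v\cdot\nabla)w-\sum_jw_j\nabla\bar v_j-r\nabla\bar\ph .
\end{equation}
Here $\Pi=\pi-w\cdot\bar v+\xi'\cdot x$, normalized to have zero mean on $B$. The curl of \eqref{weq} in $B$ bounds $R'$ in $L^2(J)$ by $C\|\mathcal O\|_{H^4(J\times B)}$. Then \eqref{weq} gives the same bound for $\Pi$ in $L^2(J\times B)$. The divergence of \eqref{weq} gives, in $\Omega$,
\begin{equation}\label{Pi}
|\Delta\Pi|+|F_1|\le C\big(|\nabla w|+|w|+|\nabla r|+|r|\big).
\end{equation}

\subparagraph{Step 2. Estimates without the spatial weight.}
Test the weak form by $g^2\Theta$, its time derivative by $g^2\Theta_t$, and the weak form itself by $g^2\Theta_t$. We obtain
\begin{gather*}
\|g\Theta\|_\cV\lesssim\Lambda^{1/2}\|g\Theta\|,\qquad
\|g\Theta_t\|_\cV\lesssim\Lambda^{1/2}\|g\Theta_t\|+\|g\Theta\|_\cV,\\
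\|g\Theta_t\|^2\le C\|g\Theta\|_\cV\|g\Theta_t\|_\cV .
\end{gather*}
Hence $\|g\Theta_t\|\lesssim\Lambda\|g\Theta\|$ and $\|g\Theta_t\|_\cV\lesssim\Lambda^{3/2}\|g\Theta\|$. The regularity theory of the stationary Stokes problem now yields
\begin{equation}\label{unw}
\|(gu)_t\|+\|gu\|_{H^2}+\|g\nabla\pi\|\lesssim\Lambda\|g\Theta\|,\qquad \|g\nabla\pi\|_{H^1}\lesssim\Lambda^{3/2}\|g\Theta\|.
\end{equation}
On $\Gamma$ we have $w=-\varrho$ and $\Pi=\pi+\xi'\cdot x$. We use the trace inequality $\|h\|_\Gamma^2\le C\|h\|\,\|h\|_{H^1}$ and the equivalence of norms on rigid motions. With $\nabla_\Gamma$ the tangential gradient, we get
\begin{equation}\label{bd}
\|g\nabla_\Gamma\Pi\|_\Gamma+s^{1/2}\|g\nabla_\Gamma w\|_\Gamma+\|(gw)_t\|_\Gamma\lesssim\Lambda^{5/4}\|g\Theta\|.
\end{equation}

\subparagraph{Step 3. The velocity.}
Let $\Sigma=\Sigma_1+\Sigma_2$, where
\begin{align*}
\Sigma_1&=s^{3/2}|gw|_s+s^{1/2}|g\nabla w|_s+s^{-1/2}|g\Delta w|_s+s^{3/2}\|g\varrho\|_\Gamma,\\
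\Sigma_2&=s^2|gr|_s+s|g\nabla r|_s+s^{1/2}|g\Delta r|_s .
\end{align*}
Since $u=w+\varrho$,
\begin{equation}\label{low}
\|g\Theta\|\le Cs^{-3/2}\Sigma .
\end{equation}
Multiply \eqref{weq} by $g$ and take the Fourier transform in time, with dual variable $\sigma$. Apply Lemma A1(ii) to each component, with $\zeta=-i\sigma/\nu$. Apply it also to $g\Pi$, with $\zeta=0$. By Plancherel's theorem, Step 1 and \eqref{bd},
\begin{align*}
\Sigma_1&\lesssim|g\nabla\Pi|_s+|gF_1|_s+\Lambda|gw|_s+\Lambda^{5/4}\|g\Theta\|,\\
|g\nabla\Pi|_s&\lesssim s^{-1/2}|g\Delta\Pi|_s+\Lambda^{5/4}\|g\Theta\|.
\end{align*}
With \eqref{Pi} and \eqref{low} this gives
\begin{equation}\label{S1}
\Sigma_1\lesssim\big(s^{-1/2}+\Lambda^{5/4}s^{-3/2}\big)\Sigma .
\end{equation}

\subparagraph{Step 4. The order parameter.}
Set $F_2=(\partial_t+\Delta^2)(gr)$. We have
\[
2\dv(e(u)\nabla\bar\ph)=\Delta w\cdot\nabla\bar\ph+2e(w):D^2\bar\ph,
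\]
so \eqref{a2} gives $|F_2|_s\lesssim(s^{1/2}+\Lambda s^{-2})\Sigma$.

To remove the coupling in \eqref{a3}, put $\ell=e^{-s\beta}g\,u\cdot\nabla\bar\ph$. On $\Gamma$ the field $u$ vanishes and $\nabla\bar\ph$ is tangential. Hence $\partial_n\ell=2g\,n\cdot e(u)\nabla\bar\ph$, that is, $\partial_n(\Delta(gr)+\ell)=0$.

Let $\rho$ be the Fourier transform of $gr$ in time, and let $\zeta^2=-i\sigma$, so that $|\re\zeta|=|\im\zeta|$. The functions $\rho_\pm=(\Delta\pm\zeta)\rho+\hat\ell$ satisfy
\[
\partial_n\rho_\pm=0,\qquad (\Delta\mp\zeta)\rho_\pm=\hat F_2+(\Delta\mp\zeta)\hat\ell,\qquad \Delta\rho=\tfrac12(\rho_++\rho_-)-\hat\ell .
\]
Lemma A1(i), applied to $\rho_\pm$, bounds $s^{3/2}|\Delta\rho|_s$. Applied next to $\rho$ with parameter $0$, it bounds $s^3|\rho|_s+s^2|\nabla\rho|_s$. The local terms containing $\rho$ are covered by Step 1, and those containing $\hat\ell$ are at most $s^{3/2}|\hat\ell|_s$.

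In all terms with $\ell$, the factor $e^{-s\beta}$ cancels the weight. Using $|\zeta|\le1+|\sigma|$, we find
\[
s\Sigma_2\lesssim|F_2|_s+s^2\|gu\|+s\|gu\|_{H^1}+\|gu\|_{H^2}+\|(gu)_t\|\lesssim|F_2|_s+s\Lambda\|g\Theta\|,
\]
by \eqref{unw} and $s\le\Lambda$. Thus $\Sigma_2$ also satisfies the bound \eqref{S1}.

\subparagraph{Step 5. Conclusion.}
We have $\Lambda^{5/4}s^{-3/2}=(s\tau^5)^{-1/4}$. For $s\ge C\tau^{-5}$ with $C$ large, absorption gives $\Sigma\lesssim0$. Since $g=1$ on $[2\tau/5,3\tau/5]$, \eqref{sm} and \eqref{low} give $\|\Theta(\tau)\|\lesssim0$. Finally, by interpolation and \eqref{sm},
\[
\|\mathcal O\|^2_{H^4(J\times B)}\le C\|\chi\mathcal O\|_{H^{-M}}\|\chi\mathcal O\|_{H^{M+8}}\le C\tau^{-C}\|\chi\mathcal O\|_{H^{-M}}\|\Theta(0)\|.
\]
Young's inequality ends the proof, because $\Lambda$ and $\tau^{-1}$ are bounded by powers of $s$.
\end{prf}

\subsection{Control by a stress and a source}

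\begin{stm}{Proposition 2.2}
For every $M\ge1$ there is $C_0\ge1$ with the following property. Let $I=[t_0,t_0+\tau]\subset I_0$, $s\ge C_0\tau^{-5}$ and $U_0\in\cV_0$. There are a symmetric matrix field $S$ and a control $f_1$, both supported in $[t_0+\tau/16,t_0+\tau/2]\times\operatorname{supp}\chi_2$, such that the solution of
\[
\cL U_1=(-\PP\dv S,f_1),\qquad U_1(t_0)=U_0,
\]
satisfies
\[
\|S\|_{C^M}+\|f_1\|_\infty+\|U_1\|_{\cY(I)}\le e^{C_0s}\|U_0\|_\cV,\qquad \|U_1(t_0+\tau)\|_\cV\le e^{-s}\|U_0\|_\cV .
\]
\end{stm}

\begin{prf}
Let $t_1=t_0+\tau/2$. Let $\Theta$ be the backward adjoint solution on $[t_0,t_1]$ with $\Theta(t_1)=\Theta_1\in\cH$, and let $\chi$ be the cutoff for this interval. We look for $S=\chi S'$ and $f_1=-\dv(\chi h')$. Then
\[
(U_1(t_1),\Theta_1)=(U_0,\Theta(t_0))+\langle(S',h'),\chi\mathcal O\rangle .
\]
The second component of $U_0$ has zero mean. So Proposition 2.1, used with $2s$ and $M+3$, gives
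\[
|(U_0,\Theta(t_0))|\le\|U_0\|\big(e^{Cs}\|\chi\mathcal O\|_{H^{-M-3}}+e^{-2s}\|\Theta_1\|\big).
\]
By the Hahn--Banach theorem there are $(S',h')\in H^{M+3}\subset C^M$, of norm at most $e^{Cs}\|U_0\|$, and $D\in\cH$, of norm at most $e^{-2s}\|U_0\|$, such that
\[
(U_0,\Theta(t_0))=-\langle(S',h'),\chi\mathcal O\rangle+(D,\Theta_1)\qquad\text{for all }\Theta_1 .
\]
Thus $U_1(t_1)=D$. On the second half of $I$, the energy estimate gives a time at which $\|U_1\|_\cV\le C\tau^{-1/2}\|D\|$. Both assertions now follow from \eqref{mr}.
\end{prf}

\section{Local exact controllability of the nonlinear system}

\begin{stm}{Theorem 3.1}
For every $T_0>0$ there is $\eps_0>0$ such that the following holds. If $[t_0,t_0+T_0]\subset I_0$, $U_0\in\cV_0$ and $\|U_0\|_\cV\le\eps\le\eps_0$, then there are a control $f$ and a solution $U\in\cY([t_0,t_0+T_0])$ of \eqref{dev} with
\[
U(t_0)=U_0,\qquad U(t_0+T_0)=0,\qquad \|f\|_\infty\le\eps^{1/4},\qquad \sup_t\|U(t)\|_\cV\le\eps^{1/4}.
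\]
\end{stm}

\begin{prf}
We show how to pass from the size $\eps$ to a size $\eps^{1+\alpha}$ in a short time, and then iterate. The norms $C^j$ refer to the variables $(t,x)$.

\subparagraph{Step 1. Response to an oscillating force.}
Let $k\ne0$ and $\lambda\ge1$. Let $h$ be a complex vector field of class $C^{160}$ with compact support in the interior of $I\times\omega$. We claim that there is a solenoidal field $Z=\lambda^{-2}\tilde he^{i\lambda k\cdot x}$, supported in $\operatorname{supp}h$, such that
\begin{equation}\label{wkb}
\|\tilde h\|_{C^2}+\lambda^{40}\big\|\cL_0Z-\PP(he^{i\lambda k\cdot x})\big\|_{L^2(I;H_\sigma)}\le C_k\|h\|_{C^{160}} .
\end{equation}
Indeed, put
\[
Z_0=\frac{(\nabla\dv-\Delta)(he^{i\lambda k\cdot x})}{\nu\lambda^4|k|^4},\qquad p_0=\frac{k\cdot h}{i\lambda|k|^2}\,e^{i\lambda k\cdot x}.
\]
Then $\dv Z_0=0$. To leading order in $\lambda$, the amplitudes of $-\nu\Delta Z_0$ and $\nabla p_0$ are the components of $h$ orthogonal and parallel to $k$. Hence
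\[
\PP(he^{i\lambda k\cdot x})-\cL_0Z_0=\PP(h_1e^{i\lambda k\cdot x}),\qquad \|h_1\|_{C^j}\le C\lambda^{-1}\|h\|_{C^{j+4}},
\]
with $\operatorname{supp}h_1\subset\operatorname{supp}h$. Forty repetitions give \eqref{wkb}.

\subparagraph{Step 2. Realization of the stress.}
Take $M=163$ in Proposition 2.2 and set
\begin{equation}\label{par}
\alpha=\frac1{200C_0},\quad s=2\alpha\log\frac1\eps,\quad \tau=\Big(\frac{C_0}s\Big)^{1/5},\quad \lambda=\eps^{-1/20},\quad A=\eps^{0.49}.
\end{equation}
On $I=[t_0,t_0+\tau]$ we obtain $S$, $f_1$, $U_1$ with
\[
\|S\|_{C^M}+\|f_1\|_\infty+\|U_1\|_{\cY(I)}\le\eps^{0.99},\qquad \|U_1(t_0+\tau)\|_\cV\le\eps^{1+2\alpha}.
\]

Let $k_j$ run over the coordinate vectors $e_i$ and the vectors $e_i\pm e_l$, $i<l$. The matrices $k_j\otimes k_j$ span the symmetric matrices, and their sum is $(2d-1)\mathrm{Id}$. Hence there are smooth positive functions $\gamma_j$ such that $X=\frac12\sum_j\gamma_j(X)^2k_j\otimes k_j$ for all symmetric $X$ near $\mathrm{Id}$.

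Let $\tilde\chi$ be a cutoff with compact support in the interior of $I\times\omega$, equal to $1$ on $\operatorname{supp}S$, with $\|\tilde\chi\|_{C^M}\le C\tau^{-M}$. Put $\rho=C_1\eps^{0.99}$ with $C_1$ large and fixed, and
\[
a_j=\tilde\chi\,\rho^{1/2}\gamma_j(\mathrm{Id}+S/\rho).
\]
Since $\tau^{-1}$ grows only like a power of $\log(1/\eps)$, for small $\eps$ we have
\[
\tfrac12\sum_ja_j^2k_j\otimes k_j=S+\rho\tilde\chi^2\mathrm{Id},\qquad \|a_j\|_{C^M}\le A .
\]
Let $Y=Y_\lambda$ be given by \eqref{Y}. Separating the frequencies, we find
\begin{align*}
&\dv\big(\nabla\bar\ph\otimes\nabla Y+\nabla Y\otimes\nabla\bar\ph+\nabla Y\otimes\nabla Y\big)\\
&\qquad=\dv S+\nabla(\rho\tilde\chi^2)+\sum_kh_ke^{i\lambda k\cdot x}+O(A^2/\lambda).
\end{align*}
Here $k$ runs over a fixed finite set of nonzero vectors, $\|h_k\|_{C^{160}}\le CA\lambda$, and the last term is estimated uniformly.

Let $Z$ be the real part of the sum of the fields given by Step 1 for the amplitudes $-h_k$. Then $Z=O(A/\lambda)$ and $\nabla Z=O(A)$, so $\dv(Z\otimes Z)=O(A^2/\lambda)$. The pair $W=(Z,Y)$ has compact support in the interior of $I\times\omega$, and
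\[
\cL W+Q(W)=(\PP\dv S+\mathcal R,\ f_2),\qquad \|\mathcal R\|_{L^2(I;H_\sigma)}\le C\big(A^2\lambda^{-1}+A\lambda^{-39}\big)\le C\eps^{1.03}.
\]
This identity defines $f_2$. The function $f_2$ vanishes outside $\omega$. It has zero mean, because $Y_t$ has zero mean and its other terms are divergences. So $f_2$ is a control, and
\[
\|f_2\|_\infty+\|W\|_{\cY(I)}\le CA\lambda^3=C\eps^{0.34}.
\]

\subparagraph{Step 3. The exact solution.}
Since $d\le3$, the space $H^2(\Omega)$ is an algebra contained in $L^\infty(\Omega)$. Therefore, for $U$ and $U'$ in a fixed small ball of $\cY(I)$,
\begin{equation}\label{Q}
\|Q(U)-Q(U')\|_{L^2(I;\cH)}\le C\big(\|U\|_{\cY(I)}+\|U'\|_{\cY(I)}\big)\|U-U'\|_{\cY(I)} .
\end{equation}
Take $f=f_1+f_2$. When we add the equations for $U_1$ and $W$, the stress cancels. Thus $U_1+W$ solves \eqref{dev} up to the error
\[
(\mathcal R,0)+Q(U_1+W)-Q(W),
\]
whose norm in $L^2(I;\cH)$ is at most $C(\eps^{1.03}+\eps^{0.34+0.99})$.

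By \eqref{mr}, \eqref{Q} and the contraction principle, \eqref{dev} has a solution with $U(t_0)=U_0$ and $\|U-U_1-W\|_{\cY(I)}\le C\eps^{1.03}$. Since $2\alpha\le0.01$, for small $\eps$ we get $U(t_0+\tau)\in\cV_0$ and
\[
\|U(t_0+\tau)\|_\cV\le\eps^{1+\alpha},\qquad \|f\|_\infty+\|U\|_{\cY(I)}\le\eps^{1/4}.
\]

\subparagraph{Step 4. Iteration.}
Repeat the construction on consecutive intervals, with $\eps_n=\eps^{(1+\alpha)^n}$ in place of $\eps$. By \eqref{par}, their lengths are
\[
\tau_n=C(1+\alpha)^{-n/5}\big(\log(1/\eps)\big)^{-1/5},
\]
and $\sum_n\tau_n<T_0$ if $\eps_0$ is small. Since $\sum_n\eps_n^{1/4}<\infty$, the concatenated solution has finite $\cY$ norm, and it tends to $0$ in $\cV$ at time $t_0+\sum_n\tau_n$. We extend $U$ and $f$ by zero.
\end{prf}

\section{Global controllability of the nonlinear system}

\subsection{Resetting the order parameter}

In this subsection we consider \eqref{ch} alone. The velocity is any given $v\in L^2(0,T;V_\sigma)$ such that
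\begin{equation}\label{K}
\|v(t)\|\le K\quad\text{for a.e. }t .
\end{equation}
Constants and controls depend on $v$ only through $K$. We begin with the free evolution.

\begin{stm}{Proposition 4.1}
Let $f=0$, $\ph(0)\in\Phi$ and $0<t\le h\le1$.

{\rm(a)} We have $\int_0^t\|\ph\|_{H^2}^2\le C$, with $C$ independent of $K$, and
\[
\|\nabla\ph(t)\|^2\le C_Kt^{-1/2},\qquad \int_0^t\|G(\ph)\|\le C_Kt^{1/4}.
\]

Let moreover $\psi\in\Phi_r$ and $y=\ph-\psi$. The following hold with $C$ depending on $K$ and $\psi$.

{\rm(b)} If $\|y(0)\|_*\le h$, then $\|y(h)\|_V^2\le Ch$.

{\rm(c)} If $\|y(0)\|_V^2\le h$, then
\[
\|y(t)\|_V^2+\int_0^t\|\nabla\mu\|^2\le Ch,\qquad \int_0^t\|G(\ph)-G(\psi)\|_{V_\sigma'}^2\le Ch^{5/4}.
\]
\end{stm}

\begin{prf}
(a) Test \eqref{ch} by $\ph$. The transport term vanishes, so \eqref{t1} and $|\ph|\le1$ give the first bound. Hence $\int_0^t\|\nabla\ph\|^2\le C\int_0^t\|\Delta\ph\|\le Ct^{1/2}$. By \eqref{chen},
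\[
\frac d{dt}E(\ph)+\frac12\|\nabla\mu\|^2\le\frac{K^2}2 .
\]
It follows that $E(\ph(t))\le C_Kt^{-1/2}$ and $\int_{t/2}^t\|\nabla\mu\|^2\le C_Kt^{-1/2}$. So $\int_{t/2}^t\|\nabla\mu\|\le C_Kt^{1/4}$. We sum over dyadic intervals and use \eqref{t3}.

(b), (c) Let $\mu_\psi=-\Delta\psi+F'(\psi)$. Testing \eqref{ch} by $Ny$ and using $F''\ge-\theta_0$, we get
\[
\frac12\frac d{dt}\|y\|_*^2+\|\nabla y\|^2\le\theta_0\|y\|^2+\big(K+\|\nabla\mu_\psi\|\big)\|y\|_* .
\]
Since $\|y\|^2\le\|y\|_*\|\nabla y\|$, Gronwall's lemma gives
\begin{equation}\label{weak}
\|y(t)\|_*^2+\int_0^t\|\nabla y\|^2\le C\big(\|y(0)\|_*^2+t^2\big).
\end{equation}
The relative energy $E_\psi=E(\ph)-E(\psi)-(\mu_\psi,y)$ satisfies
\[
\tfrac14\|\nabla y\|^2-C\|y\|_*^2\le E_\psi\le C\|y\|_V^2 .
\]
The upper bound holds because $F$ is bounded and $\max|\psi|<1$. Moreover,
\[
\frac d{dt}E_\psi=-\big(\nabla\mu-\ph v,\nabla\mu-\nabla\mu_\psi\big)\le-\tfrac12\|\nabla\mu\|^2+C .
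\]
With \eqref{weak}, this proves the first estimate in (c).

Under the hypothesis of (b), \eqref{weak} gives a time in $(0,h)$ at which $\|y\|_V^2\le Ch$. The estimate just proved, started at that time, gives (b).

Finally, under the hypothesis of (c), we use \eqref{t2}, \eqref{t3} and $|y|\le2$ to get
\[
\|\nabla y\|_{L^4}^4\le C\|y\|_\infty\|y\|_{H^2}^2\le C\|y\|_V^{1/2}\|y\|_{H^2}^{5/2}\le Ch^{1/4}(1+\|\nabla\mu\|^2).
\]
Since $\|G(\ph)-G(\psi)\|_{V_\sigma'}^2\le C(\|\nabla y\|^2+\|\nabla y\|_{L^4}^4)$, integration in time ends the proof.
\end{prf}

The next proposition is where the control acts at a distance.

\begin{stm}{Proposition 4.2}
Let $\psi\in\Phi$ and $K,K',\delta>0$. There is $f_0\in C_c^\infty(\omega)$, of zero mean, such that the following holds for all small $\tau>0$. If $f=f_0/\tau$ on $(0,\tau)$, $\|\nabla\ph(0)\|\le K'$ and \eqref{K} holds, then
\[
\|\ph(\tau)-\psi\|_*<\delta,\qquad \int_0^\tau\|G(\ph)\|\,dt<\delta .
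\]
\end{stm}

\begin{prf}
We first describe the limit $\tau\to0$ for an arbitrary $f_0$, and then choose $f_0$.

\subparagraph{Step 1. The limit problem.}
Let $h=Nf_0$. Take any $\tau_n\to0$ and any corresponding velocities and solutions. In the time $s=t/\tau_n\in[0,1]$, and with $q_n=\tau_n\mu_n$, the equation is
\[
\partial_s\ph_n=\Delta(q_n-h)-\tau_n\dv(\ph_nv_n).
\]
Identity \eqref{chen} gives
\begin{equation}\label{qn}
\int_0^1\|\nabla q_n\|^2\,ds\le C\tau_n+\int_0^1(\nabla h+\tau_n\ph_nv_n,\nabla q_n)\,ds .
\end{equation}
By this and \eqref{t1}, $q_n$ is bounded in $L^2(0,1;V)$, and $\ph_n$ is bounded in $H^1(0,1;V')$. Along a subsequence, $q_n\to q$ weakly in $L^2(0,1;V)$, and $\ph_n\to\ph$ in $C([0,1];V')$ and weakly$^*$ in $L^\infty$.

Let $\zeta(s,x)$ be smooth with $|\zeta|\le1$. Since $F$ is bounded and $F''\ge-\theta_0$, we have $F'(\ph_n)(\ph_n-\zeta)\ge-C$. Hence
\[
(q_n,\ph_n-\zeta)\ge-\tau_n\big(\tfrac14\|\nabla\zeta\|^2+C\big).
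\]
In the limit, $\iint q\ph\ge\iint q\zeta$ for all such $\zeta$. Thus
\begin{equation}\label{HS}
\partial_s\ph=\Delta(q-h),\qquad |\ph|\le1,\qquad q\ph=|q|,
\end{equation}
with the Neumann condition in the weak sense.

\subparagraph{Step 2. The impulse vanishes.}
For a.e.\ $s$, the function $s'\mapsto(q(s),\ph(s'))$ has a maximum at $s'=s$. Therefore $\langle\partial_s\ph,q\rangle=0$, that is, $\|\nabla q\|^2=(\nabla h,\nabla q)$. Comparing with \eqref{qn}, we see that $\nabla q_n\to\nabla q$ strongly in $L^2((0,1)\times\Omega)$.

Next, the nonnegative functions $|q|-q\ph_n$ have integrals tending to $0$. So $\ph_n\to\operatorname{sign}q$ in measure on $\{q\ne0\}$, while $\nabla q=0$ a.e.\ on $\{q=0\}$. It follows that $\ph_n\nabla q_n\to\nabla|q|$ strongly in $L^2$. The limit is a gradient, so
\[
\int_0^{\tau_n}\|G(\ph_n)\|\,dt=\int_0^1\|\PP(\ph_n\nabla q_n)\|\,ds\longrightarrow0 .
\]

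\subparagraph{Step 3. Relaxation in the limit problem.}
By $\langle\partial_s\ph,q\rangle=0$,
\[
\int_0^1\|\nabla(q-h)\|^2\,ds=(h,\ph(1)-\ph(0))\le2\|h\|_{L^1}.
\]
The relation between $\ph$ and $q$ in \eqref{HS} is monotone, so $\|\ph(s+\sigma)-\ph(s)\|_*$ is nonincreasing in $s$ for each $\sigma>0$. Hence $\|\partial_s\ph\|_*=\|\nabla(q-h)\|$ is nonincreasing, and
\begin{equation}\label{rel}
\|\nabla(q(s)-h)\|^2\le4\|h\|_{L^1}\qquad\text{for a.e. }s\in(\tfrac12,1).
\end{equation}

\subparagraph{Step 4. Choice of $f_0$.}
Let $\eta\in(0,1)$, and let $B_0$ be a ball with $\overline{B_0}\subset\omega$ and $|B_0|<\eta/2$. There are a finite union $D$ of disjoint closed balls in $\Omega\setminus\overline{B_0}$, and a function $\xi$ equal to $1$ or $-1$ on each ball and to $0$ outside $D$, such that
\[
|\Omega\setminus D|<\eta,\qquad \|\xi-\psi\|_{V'}<\eta .
\]
To see this, approximate $\psi$ weakly by functions with values $\pm1$ on open sets, take $B_0$ smaller if necessary, and apply Vitali's covering theorem. Since $d\ge2$, the set $\Omega\setminus D$ is connected.

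We claim that $\|Nf_1+c-\xi\|_{L^2(D)}<\eta$ for some constant $c$ and some $f_1\in C_c^\infty(B_0)$ of zero mean. Let $g\in L^2(D)$, extended by zero, be orthogonal to all the functions $Nf_1+c$. Then $g$ has zero mean and $Ng$ is constant on $B_0$. Being harmonic in $\Omega\setminus D$, the function $Ng$ is constant there. By the divergence theorem, $g$ has zero integral on each ball of $D$. So $g$ is orthogonal to $\xi$, which proves the claim.

Take $f_0=\Lambda f_1$. If $\Lambda$ is large, \eqref{rel} and Poincar\'e's inequality give constants $c(s)$ such that
\[
\|\Lambda^{-1}q(s)-c(s)-\xi\|_{L^2(D)}<2\eta\qquad\text{for a.e. }s\in(\tfrac12,1).
\]
Thus $|\Lambda^{-1}q(s)-c(s)-\xi|<1$ on a set $D_s\subset D$ with $|\Omega\setminus D_s|<5\eta$.

If $c(s)\ge0$, then $q(s)>0$ on $D_s\cap\{\xi=1\}$, so $\ph(s)=1$ there. Hence $\ph(s)\ge\xi$ on $D_s$. If $c(s)\le0$, we get $\ph(s)\le\xi$ on $D_s$ in the same way. In both cases
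\[
\int_\Omega(\ph(s)-\xi)=\int_\Omega(\psi-\xi)=O(\eta)
\]
implies $\|\ph(s)-\xi\|_{L^1}\le C\eta$. Therefore $\|\ph(s)-\psi\|_*\le C\eta^{1/2}$, and by continuity this also holds at $s=1$.

Choose $\eta$ with $C\eta^{1/2}<\delta$. The choice of $f_0$ does not depend on the sequence taken in Step 1, so the proposition follows by contradiction.
\end{prf}

\begin{stm}{Proposition 4.3}
Let $\psi\in\Phi$ and $K,\eps>0$. There are $\tau<\eps$ and a control on $(0,\tau)$ such that, for every $\ph(0)\in\Phi$ and every $v$ satisfying \eqref{K},
\[
\|\ph(\tau)-\psi\|_V<\eps,\qquad \int_0^\tau\|G(\ph)\|\,dt<\eps .
\]
\end{stm}

We call this control a \emph{reset to $\psi$ with tolerance $\eps$}.

\medskip
\begin{prf}
By density we may take $\psi\in\Phi_r$. First let the solution evolve freely for a time $\delta$. By Proposition 4.1(a), $\|\nabla\ph\|$ is then bounded by some $K'$ independent of $\ph(0)$. Next apply the pulse of Proposition 4.2, with duration less than $\delta$. Then let the solution evolve freely for another time $\delta$.

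By Proposition 4.1(b), the final error in $V$ is at most $C\delta^{1/2}$. The integral of $\|G(\ph)\|$ is at most $\delta+2C_K\delta^{1/4}$. It remains to take $\delta$ small.
\end{prf}

\begin{stm}{Proposition 4.4}
Let $\psi:[0,T]\to\Phi_r$ be a step function, $\ph_1\in\Phi$ and $K,\delta>0$. There is a control, piecewise constant in time with values in $C_c^\infty(\omega)$, such that for every $\ph(0)\in\Phi$ and every $v$ satisfying \eqref{K},
\[
\|G(\ph)-G(\psi)\|_\cF<\delta,\qquad \|\ph(T)-\ph_1\|_V<\delta .
\]
\end{stm}

\begin{prf}
End the interval $[0,T]$ with a reset to $\ph_1$. Take its tolerance less than $\delta$, and so small that this last part contributes less than $\delta/2$ to the norm in $L^1(0,T;H_\sigma)$.

Divide the remaining time into $O(1/h)$ intervals, of length between $h/2$ and $h$, on each of which $\psi$ is constant. Begin each interval with a reset to the value of $\psi$, with tolerance $h^2$, and take $f=0$ on the rest of it.

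On the union of these resets, $G(\ph)-G(\psi)$ has norm $O(h)$ in $L^1(0,T;H_\sigma)$. On the union of the free parts, its squared norm in $L^2(0,T;V_\sigma')$ is $O(h^{1/4})$, by Proposition 4.1(c). We take $h$ small.
\end{prf}

\subsection{Steering the fluid}

\begin{prf}[Proof of Theorem 1.2]
Assume $\eps<1$ and write $\mathcal M(w)=w_t+\PP(\dv(w\otimes w)-\nu\Delta w)$.

\subparagraph{Step 1. A reference path.}
Approximate $v^*$ within $\eps/8$ in $C([0,T];H_\sigma)$ by a path that is piecewise affine in time, with solenoidal values in $C_c^\infty(\Omega)$. Let $\delta\in(0,\eps/8)$. Choose a solenoidal $w_0\in C_c^\infty(\Omega)$ with $\|w_0-v_0\|<\delta$, and join $w_0$ affinely to this path over a very short time. We obtain a path $w^1$ with
\[
\|w^1(0)-v_0\|<\delta,\qquad \sup_t\|w^1-v^*\|<\eps/4,\qquad \int_0^T\|w^1\|_\infty^2\,dt\le L,
\]
where $L$ does not depend on $\delta$.

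\subparagraph{Step 2. A pattern producing the required force.}
By Korn's inequality, every $g\in V_\sigma'$ has the form $\langle g,z\rangle=\int_\Omega S:\nabla z$ with a symmetric $S\in L^2$. Adding $|S|\,\mathrm{Id}$ to $S$ does not change $g$ and makes $S$ positive semidefinite. Such an $S$ is an $L^2$ limit of fields
\begin{equation}\label{Sa}
S=\tfrac12\sum_ja_j^2k_j\otimes k_j,\qquad a_j\in C_c^\infty(\Omega),\quad k_j\ne0,\quad k_i\ne\pm k_j\ \ (i\ne j).
\end{equation}
Indeed, approximate it by simple functions, diagonalize their values, smooth the coefficients and rescale the vectors. Hence $\mathcal M(w^1)$ is within $\delta/2$ in $\cF$ of a step function whose values come from stresses of the form \eqref{Sa}.

For each of these finitely many stresses put $\psi_\lambda=m+Y_\lambda$, with $Y_\lambda$ as in \eqref{Y}. For large $\lambda$ we have $\psi_\lambda\in\Phi_r$, and $\nabla\psi_\lambda\otimes\nabla\psi_\lambda\to S$ weakly$^*$ in $L^\infty$. Let $z_\lambda\in V_\sigma$ solve
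\[
\nu(\nabla z_\lambda,\nabla z)=\int_\Omega(\nabla\psi_\lambda\otimes\nabla\psi_\lambda-S):\nabla z\qquad\text{for all }z\in V_\sigma .
\]
By the $W^{1,4}$ estimate for the Stokes problem, $z_\lambda\to0$ weakly in $W^{1,4}$, and hence uniformly.

Regard $\psi_\lambda$ and $z_\lambda$ as step functions of time. Replace each jump of $z_\lambda$ by an affine interpolation over a time $1/\lambda$. This changes $z_\lambda$ by $o(1)$ in $L^2(0,T;V_\sigma)$, and the time derivative of the result is $o(1)$ in $L^1(0,T;H_\sigma)$. So, for a fixed large $\lambda$, the path $w=w^1+z_\lambda$ and the step function $\psi=\psi_\lambda$ satisfy
\begin{gather*}
\|G(\psi)-\mathcal M(w)\|_\cF<\delta,\qquad \|w(0)-v_0\|<2\delta,\\
\sup_t\|w-v^*\|<\eps/2,\qquad \int_0^T\|w\|_\infty^2\,dt\le L+1 .
\end{gather*}

\subparagraph{Step 3. Conclusion.}
Take the control of Proposition 4.4 for $\psi$, $\ph_1$, $\delta$ and $K=\sup_t\|v^*\|+2$. Let $(v,\ph)$ be any weak solution, and let $t_*\in[0,T]$ be the largest time such that $\|v\|\le K$ on $[0,t_*]$.

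Apply Proposition 4.4 to the velocity $v1_{(0,t_*)}$. The corresponding solution of \eqref{ch} coincides with $\ph$ up to time $t_*$. Since $G(\ph)\in L^2(0,T;H_\sigma)$, the norm of $G(\ph)-\mathcal M(w)$ in $\cF$ is less than $3\delta$ on $[0,t_*+\sigma]\cap[0,T]$, for some $\sigma>0$.

By Lemma A2, $\|v-w\|\le C\delta$ on this interval, with $C$ depending only on $\nu$ and $L$. Choose $\delta$ with $C\delta<\eps/2$. Then $\|v-v^*\|<\eps$ on the same interval, which forces $t_*=T$. Both assertions follow.
\end{prf}

\begin{prf}[Proof of Theorem 1.1]
By Lemma A3, $(\bar v,\bar\ph)$ is regular on some interval $I_0=[t_1,t_2]\subset(0,T)$ with $0<t_2-t_1\le1$. Let $\eps_0$ be given by Theorem 3.1 for $T_0=(t_2-t_1)/3$. Put $w=\bar v(t_1)$ and $\psi=\bar\ph(t_1)\in\Phi_r$, and let $0<h<T_0$.

Theorem 1.2 gives a controlled weak solution on $[0,t_1]$ with
\[
\|v(t_1)-w\|+\|\ph(t_1)-\psi\|_V<h .
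\]
Continue it on $[t_1,t_1+h]$ by a weak solution with $f=0$ that starts at time $t_1$. By \eqref{kin}, \eqref{t3} and the first bound in Proposition 4.1(a), its velocity satisfies \eqref{K} with $K$ independent of $h$.

Apply Proposition 4.1(c), and then Lemma A2 with the constant path $w$. The smooth field $G(\psi)-\mathcal M(w)$ contributes $O(h)$ in $L^1(t_1,t_1+h;H_\sigma)$. We obtain
\[
\sup_{[t_1,t_1+h]}\|\ph-\psi\|_V^2+\int_{t_1}^{t_1+h}\|\nabla\mu\|^2\le Ch,\qquad \int_{t_1}^{t_1+h}\|\nabla(v-w)\|^2\le Ch^{5/4}.
\]
So there is $t'\in(t_1,t_1+h)$ with $\|\nabla\mu(t')\|\le C$ and $\|\nabla(v(t')-w)\|^2\le Ch^{1/4}$.

By \eqref{t3} and \eqref{t2}, $\ph(t')\to\psi$ uniformly as $h\to0$. Hence $\ph(t')$ stays away from $\pm1$, $F'(\ph(t'))$ is bounded in $V$, and $\ph(t')$ is bounded in $H^3(\Omega)$. By interpolation, $\ph(t')\to\psi$ in $H^2(\Omega)$. For small $h$, the difference $(v-\bar v,\ph-\bar\ph)(t')$ therefore lies in $\cV_0$ and has norm at most $\eps_0$.

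From time $t'$ we use the control and the strong solution of Theorem 3.1. This solution meets $(\bar v,\bar\ph)$ at time $t'+T_0<t_2$. After that we take $f=0$ and follow $(\bar v,\bar\ph)$. Each of the four pieces satisfies \eqref{kin} from its initial time, so their concatenation is a weak solution.
\end{prf}

\section{Appendix}

In the first lemma $B$ is the ball fixed in Section 2. The symbols $|w|_s$ and $|w|_{s,B}$ denote the norms of $e^{s\beta}w$ in $L^2(\Omega)$ and $L^2(B)$.

\begin{stm}{Lemma A1}
There are a smooth function $\beta\ge0$ vanishing on $\Gamma$, and constants $C$, $s_0$, such that the following holds for $s\ge s_0$ and every complex $w\in H^2(\Omega)$. Put
\[
I_s(w)=s^{3/2}|w|_s+s^{1/2}|\nabla w|_s+s^{-1/2}|\Delta w|_s .
\]

{\rm(i)} If $\partial_nw=0$ on $\Gamma$ and $|\re\zeta|\le|\im\zeta|$, then
\[
I_s(w)\le C\big(|(\Delta+\zeta)w|_s+s^{3/2}|w|_{s,B}\big).
\]

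{\rm(ii)} If $\re\zeta=0$, then, with no boundary condition,
\begin{align*}
I_s(w)+s^{3/2}\|w\|_\Gamma\le C\big(&|(\Delta+\zeta)w|_s+s^{3/2}|w|_{s,B}\\
&+s^{1/2}\|\nabla_\Gamma w\|_\Gamma+s^{-1/2}|\zeta|\,\|w\|_\Gamma\big).
\end{align*}
\end{stm}

\begin{prf}
We follow the method of \cite{FI}, including its use of two weights for the Neumann condition. By \cite[Lemma 1.1]{FI} there is a smooth $\eta$ that is positive in $\Omega$, vanishes on $\Gamma$, and has no critical point in $\overline\Omega\setminus B$. Replacing $\eta$ by $e^{c\eta}-1$ with $c$ large, we may assume $\Delta\eta\ge0$ on $\Gamma$.

Let $\vartheta=e^{\pm\kappa\eta}$ and $u=e^{s(\vartheta-1)}w$. Then $e^{s(\vartheta-1)}(\Delta+\zeta)w=L_1u+L_2u$, where
\[
L_1=\Delta+s^2|\nabla\vartheta|^2+\re\zeta,\qquad L_2=-2s\nabla\vartheta\cdot\nabla-s\Delta\vartheta+i\im\zeta .
\]
Integration by parts gives
\begin{align*}
2\re(L_1u,L_2u)={}&\int_\Omega\Big(4sD^2\vartheta(\nabla u,\nabla\bar u)+4s^3D^2\vartheta(\nabla\vartheta,\nabla\vartheta)|u|^2\Big)\\
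&+2s\re\int_\Omega\bar u\,\nabla u\cdot\nabla\Delta\vartheta+\int_\Gamma\mathcal B,
\end{align*}
with
\begin{align*}
\mathcal B={}&-2s\,\partial_n\vartheta\Big(|\partial_nu|^2-|\nabla_\Gamma u|^2+(s^2|\nabla\vartheta|^2+\re\zeta)|u|^2\Big)\\
&-2s\Delta\vartheta\,\re(\bar u\,\partial_nu)+2\im\zeta\,\im(\bar u\,\partial_nu).
\end{align*}
We have $D^2\vartheta=\vartheta(\kappa^2\nabla\eta\otimes\nabla\eta\pm\kappa D^2\eta)$. So, for large $\kappa$, the integrals over $\Omega$ add up to at least
\[
cs^3\kappa^4\int_\Omega\vartheta^3|u|^2-C_1s\kappa\int_\Omega\vartheta|\nabla u|^2-C_\kappa s\|u\|\,\|\nabla u\|-C_\kappa s^3\int_B|u|^2 .
\]
Here $c$ and $C_1$ do not depend on $\kappa$ or on the sign in $\vartheta$.

The imaginary part of $(L_2u,\vartheta u)$ gives
\[
|\im\zeta|\int_\Omega\vartheta|u|^2\le C_\kappa\|L_2u\|\,\|u\|+2s\int_\Omega\vartheta|\nabla\vartheta|\,|u|\,|\nabla u| .
\]
We insert this in the real part of $(L_1u,\vartheta u)$ and use $|\re\zeta|\le|\im\zeta|$. For $s\ge s_0(\kappa)$ we find
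\[
\int_\Omega\vartheta|\nabla u|^2\le Cs^2\kappa^2\int_\Omega\vartheta^3|u|^2+C_\kappa\big(\|L_1u\|+\|L_2u\|\big)\|u\|+2\re\int_\Gamma\bar u\,\partial_nu .
\]
Multiply this by $(C_1+1)s\kappa$, fix $\kappa$ large, and then take $s$ large. We obtain
\begin{equation}\label{car}
c\big(s^3\|u\|^2+s\|\nabla u\|^2+\|L_2u\|^2\big)+\int_\Gamma\mathcal B'\le\|L_1u+L_2u\|^2+Cs^3\int_B|u|^2,
\end{equation}
where $\mathcal B'=\mathcal B-2(C_1+1)s\kappa\,\re(\bar u\,\partial_nu)$.

Set $\beta=e^{\kappa\eta}-1$. Since $|\zeta|\,\|u\|\le C(\|L_2u\|+s\|\nabla u\|+s\|u\|)$, the first term of \eqref{car} with the sign $+$ controls $I_s(w)^2$, up to $s^{-1}|(\Delta+\zeta)w|_s^2$. It remains to examine $\mathcal B'$.

(i) Add the inequalities \eqref{car} for the two signs. The weight with the sign $-$ is the smaller one, so the right-hand side has the required form. On $\Gamma$ we have $u=w$, $\partial_n\vartheta=\pm\kappa\partial_n\eta$, $\partial_nu=s\,\partial_n\vartheta\,w$ and $\Delta\vartheta=\kappa^2|\nabla\eta|^2\pm\kappa\Delta\eta$. All boundary terms cancel except
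\[
-4s^2\kappa^2\,\partial_n\eta\,\Delta\eta\,|w|^2\ge0 .
\]

(ii) Use the sign $+$ only. Since $\partial_n\vartheta\le-c<0$ and $\re\zeta=0$, Young's inequality gives, for large $s$,
\[
\mathcal B'\ge cs^3|w|^2-Cs|\nabla_\Gamma w|^2-Cs^{-1}|\zeta|^2|w|^2 ,
\]
and the assertion follows.
\end{prf}

\begin{stm}{Lemma A2}
Let $(v,\ph)$ be a weak solution on $[0,T]$. Let $w:[0,T]\to V_\sigma$ be Lipschitz, with $\int_0^T\|w\|_\infty^2\,dt\le L$. Then
\[
\sup_t\|v-w\|^2+\int_0^T\|\nabla(v-w)\|^2\le C\big(\|v(0)-w(0)\|^2+\|G(\ph)-\mathcal M(w)\|_\cF^2\big),
\]
with $C$ depending only on $\nu$ and $L$, when $V_\sigma$ is normed by $\|\nabla\cdot\|$.
\end{stm}

\begin{prf}
Let $z=v-w$. We combine \eqref{kin} with \eqref{ns} tested by $w$, as in the usual weak-strong uniqueness argument, and obtain
\[
\frac12\|z(t)\|^2+\nu\int_0^t\|\nabla z\|^2\le\frac12\|z(0)\|^2+\int_0^t\Big(\big((z\cdot\nabla)z,w\big)+\langle G(\ph)-\mathcal M(w),z\rangle\Big).
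\]
The trilinear term is at most $\frac\nu4\|\nabla z\|^2+\nu^{-1}\|w\|_\infty^2\|z\|^2$. Gronwall's lemma concludes the proof.
\end{prf}

\begin{stm}{Lemma A3}
Every weak solution of the uncontrolled system is regular on some nondegenerate compact interval contained in $(0,T)$.
\end{stm}

\begin{prf}
We use the regularity theorem of \cite{AGG} for \eqref{ch} with $f=0$ and a velocity in $L^\infty(0,T;H_\sigma)\cap L^2(0,T;V_\sigma)$. It gives, for every $\delta>0$,
\[
\ph_t\in L^2(\delta,T;V),\qquad \ph\in L^\infty(\delta,T;H^2(\Omega)).
\]
Hence $\ph$ is continuous on $(0,T]\times\overline\Omega$. For a.e.\ $t$ we also have $\Delta\mu=\ph_t+v\cdot\nabla\ph\in H$, so $\mu(t)\in L^\infty(\Omega)$.

At such a time, the maximum principle for $-\Delta\ph+\theta\operatorname{artanh}\ph=\mu+\theta_0\ph$ gives $\max|\ph(t)|<1$. By continuity this persists on an interval.

In that interval choose a time at which $v\in V_\sigma$ and from which \eqref{kin} holds. The force $G(\ph)$ belongs to $L^2(0,T;H_\sigma)$. By local existence and weak-strong uniqueness for the Navier--Stokes equations, $v$ is a strong solution for a short time. Since $F$ is smooth on the range of $\ph$, the usual parabolic bootstrap gives smoothness in the interior of this last interval.
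\end{prf}

\begin{thebibliography}{99}\small

\bibitem{Abels} H. Abels, On a diffuse interface model for two-phase flows of viscous, incompressible fluids with matched densities, Arch. Ration. Mech. Anal. 194 (2009), 463--506.

\bibitem{AGG} H. Abels, H. Garcke, A. Giorgini, Global regularity and asymptotic stabilization for the incompressible Navier--Stokes--Cahn--Hilliard model with unmatched densities, Math. Ann. 389 (2024); arXiv:2209.10836.

\bibitem{AS} A. Agrachev, A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, J. Math. Fluid Mech. 7 (2005), 108--152.

\bibitem{AFR} B. Azmi, M. Fritz, S. S. Rodrigues, Stabilization to trajectories of nonisothermal Cahn--Hilliard equations, arXiv:2411.04018.

\bibitem{BDMM} M. Bag, S. Dharmatti, S. Majumdar, D. Mitra, Local controllability of the Cahn--Hilliard--Burgers' equation around certain steady states, arXiv:2601.22611.

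\bibitem{BCGM} V. Barbu, P. Colli, G. Gilardi, G. Marinoschi, Feedback stabilization of the Cahn--Hilliard type system for phase separation, J. Differential Equations 262 (2017), 2286--2334.

\bibitem{CL} J.-M. Coron, P. Lissy, Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components, Invent. Math. 198 (2014), 833--880.

\bibitem{CMS} J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, J. Eur. Math. Soc. 22 (2020), 1625--1673.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, Invent. Math. 193 (2013), 377--407.

\bibitem{DR} J. I. D\'iaz, A. M. Ramos, On the approximate controllability for higher order parabolic nonlinear equations of Cahn--Hilliard type, in: Control and Estimation of Distributed Parameter Systems, Birkh\"auser, 1998.

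\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov, J.-P. Puel, Local exact controllability of the Navier--Stokes system, J. Math. Pures Appl. 83 (2004), 1501--1542.

\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, Controllability of Evolution Equations, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GMT} A. Giorgini, A. Miranville, R. Temam, Uniqueness and regularity for the Navier--Stokes--Cahn--Hilliard system, SIAM J. Math. Anal. 51 (2019), 2535--2574.

\bibitem{Guz} P. Guzm\'an, Local exact controllability to the trajectories of the Cahn--Hilliard equation, Appl. Math. Optim. 82 (2020), 279--306.

\bibitem{HMT} V. Hern\'andez-Santamar\'ia, S. Majumdar, L. de Teresa, Global controllability of the Cahn--Hilliard equation, arXiv:2512.12562.

\bibitem{HMW} V. Hern\'andez-Santamar\'ia, S. Majumdar, Y. Wu-Zhang, Global strong solutions of the three-dimensional Cahn--Hilliard--Navier--Stokes system via finite-dimensional scalar forcing, arXiv:2610.40898.

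\bibitem{HH} P. C. Hohenberg, B. I. Halperin, Theory of dynamic critical phenomena, Rev. Mod. Phys. 49 (1977), 435--479.

\bibitem{HLZZ} F. Huang, Z. Liu, P. Zhang, Y. Zhuo, Global controllability of the Navier--Stokes equations with a scalar control, arXiv:2612.48905.

\bibitem{Lax} P. D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, Comm. Pure Appl. Math. 9 (1956), 747--766.

\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

\bibitem{NS1} Global controllability of the Navier--Stokes equations with no-slip walls, preprint, arXiv:2612.21185.

\bibitem{NS2} Small time global controllability of Navier--Stokes equations, preprint, arXiv:2612.24492.

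\end{thebibliography}

\end{document}
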